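\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OB}{\mathcal{O}}
\newcommand{\CPb}{\overline{\C P}{}^2}

\begin{document}

\title[Achiral Lefschetz pencils and log-symplectic structures]{Achiral Lefschetz pencils and log-symplectic structures on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Lefschetz pencil is called achiral if its critical points may have either orientation. We prove that every closed oriented four-manifold with indefinite intersection form admits such a pencil, and that at most two negative critical points are needed when $b_2\geq 3$. The pencils are obtained by completing a fibration over the disk with a disk bundle. This is possible because iterated cables of an open book absorb all of its positive stabilizations. Using the Gompf--Thurston construction for Lie algebroids, we deduce that a closed oriented four-manifold has a blow-up carrying a log-symplectic structure with nonempty singular locus if and only if $b^+>0$.
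\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the work of Donaldson \cite{Don} and Gompf \cite{GS}, a closed four-manifold is symplectic exactly when it admits a Lefschetz pencil. If one also allows \emph{negative} critical points, whose complex model reverses the orientation, one obtains \emph{achiral} Lefschetz pencils and fibrations. These are still encoded by words in Dehn twists, and they are the maps which give rise to log-symplectic structures \cite{Cav,CK19}.

Which closed four-manifolds admit an achiral Lefschetz pencil? Gompf and Stipsicz \cite[Section 8.4]{GS} found an obstruction for definite manifolds. For indefinite manifolds, to our knowledge, neither an obstruction nor a general construction was known, even in the simply connected case. The existing constructions either change the manifold or allow worse singularities. Building on Harer \cite{Har}, Etnyre and Fuller \cite{EF} obtain an achiral Lefschetz fibration after surgery on a circle, and so on $X\#(S^2\times S^2)$ when $X$ is simply connected. The pencils and fibrations of Auroux--Donaldson--Katzarkov \cite{ADK} and of Gay--Kirby \cite{GK07} have circles of fold singularities. Negative critical points can be traded for such circles \cite{Lek}, but no general way of removing the circles was known.

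In this paper we answer the question for all indefinite four-manifolds, with no assumption on the fundamental group. The following is our main result (Theorem~\ref{thm:indefinite}). A more precise version, which controls the class of the fiber, is Theorem~\ref{thm:precise}.

\begin{thm}\label{thm:A}
Every closed oriented four-manifold with indefinite intersection form admits an achiral Lefschetz pencil.
\end{thm}

Our pencils have a nonempty base locus, and all base points are positively oriented. We also determine how many negative critical points are needed (Theorem~\ref{thm:count}).

\begin{thm}\label{thm:B}
Let $X$ be a closed oriented indefinite four-manifold with $b_2\geq3$, and let $q\geq 1$. Then $X$ admits an achiral Lefschetz pencil with exactly $q$ negative critical points if and only if $q\equiv 1-b_1+b^+ \pmod 2$.
\end{thm}

Thus one or two negative critical points always suffice. Cavalcanti \cite{Cav} showed that a simply connected four-manifold becomes log-symplectic after a connected sum with $S^2\times S^2$ or with $\C P^2\#\CPb$. We show that blow-ups alone suffice whenever cohomology allows it, for any fundamental group (Theorem~\ref{thm:log}).

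\begin{thm}\label{thm:C}
A closed oriented four-manifold $X$ has a blow-up $X\#N\CPb$ admitting a log-symplectic structure with nonempty singular locus if and only if $b^+(X)>0$.
\end{thm}

Our construction resembles the scheme introduced by Cavalcanti and Klaasse \cite{CK18} for stable generalized complex structures. They \emph{complete} a Lefschetz fibration over the disk by gluing in a disk bundle over a torus whose circle bundle has the required monodromy. They then apply a Gompf--Thurston theorem for Lie algebroids to the result, as we do for Theorem~\ref{thm:C}. We complete with a disk bundle over a surface of high genus, and we glue along open books as in \cite{GK07}.

The difficulty is to make the monodromies agree. The fibration over the disk can be stabilized freely. On the disk bundle we can only raise the degree of the pencil, which replaces its boundary open book by a cable. The following result (Theorem~\ref{thm:cofinal}) says that this one operation is enough.

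\begin{thm}\label{thm:D}
Let $\OB_0,\OB_1,\dots$ be open books on a closed three-manifold, each obtained from the previous one by taking a $(2,n)$-cable of the binding with $n\geq4$. Then any open book supporting the same contact structure as $\OB_0$ can be positively stabilized to $\OB_j$, for all large $j$.
\end{thm}

Cabling is the counterpart for open books of degree doubling for pencils \cite{AK,Smi}, and monodromies of cables were computed by Baker, Etnyre and Van Horn-Morris \cite{BEV}. The point here is that a cable contains a stabilization along \emph{any prescribed arc}. The fibration over the disk is built with overtwisted contact structures, by adapting arguments from \cite{EF,EM,GK04}. Throughout we rely on the Giroux correspondence.

Indefiniteness cannot be dropped from Theorem~\ref{thm:A} (Example~\ref{exa:definite}). We do not determine which definite manifolds admit pencils, and we do not bound $N$ in Theorem~\ref{thm:C}.

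Unless stated otherwise, manifolds are smooth, compact, connected and oriented. We write $\chi$ and $\sigma$ for the Euler characteristic and the signature, and $D_r\subset\C$ for the closed disk of radius $r$.

\subsection*{Organization of the paper}
In Section~\ref{sec:prelim} we recall achiral pencils and open books, and state the results from contact topology that we use.

In Section~\ref{sec:cables} we study cables and prove Theorem~\ref{thm:D}.

In Section~\ref{sec:completion} we introduce the standard model on a disk bundle and use it to complete fibrations to pencils (Proposition~\ref{prop:completion}).

In Section~\ref{sec:disk} we construct a fibration on the complement of a suitable surface (Proposition~\ref{prop:complement}).

In Section~\ref{sec:pencils} we prove Theorems~\ref{thm:A} and~\ref{thm:B}.

In Section~\ref{sec:applications} we prove Theorem~\ref{thm:C} and give examples.

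\section{Achiral Lefschetz pencils and open books}\label{sec:prelim}

This section fixes definitions and collects known results. General references are \cite{Etn,GS}.

\subsection{Pencils and fibrations}
Let $f$ be a map from a four-manifold to a surface. A critical point of $f$ is \emph{positive}, respectively \emph{negative}, if $f=z_1^2+z_2^2$ in complex charts for which the chart on the four-manifold preserves, respectively reverses, the orientation.

\begin{defn}
An \emph{achiral Lefschetz pencil} on a closed four-manifold $X$ consists of a nonempty finite set $\Lambda\subset X$ and a smooth map $f\colon X\setminus\Lambda\to\C P^1$ such that:
\begin{itemize}
\item $f=[z_1:z_2]$ in an orientation preserving chart around each point of $\Lambda$;
\item every critical point is positive or negative, and the critical values are distinct;
\item the \emph{fibers} $f^{-1}(y)\cup\Lambda$ are connected.
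\end{itemize}
\end{defn}

Blowing up $\Lambda$ gives an achiral Lefschetz fibration over $S^2$ having the exceptional spheres as sections. A pencil with $q$ negative critical points defines an almost-complex structure away from these points. Its first Chern class $\kappa$ is an integral lift of $w_2(X)$, and by \cite[Section 8.4]{GS} it satisfies
\begin{equation}\label{eq:q}
4q=2\chi(X)+3\sigma(X)-\kappa^2.
\end{equation}

\begin{defn}
An \emph{achiral Lefschetz fibration over the disk} is a map $\pi\colon W\to D_1$ on a four-manifold with corners, whose regular fiber $P$ is connected with nonempty boundary. Its critical points are interior, are positive or negative, and have distinct values. The boundary of $W$ consists of the \emph{vertical face} $\pi^{-1}(\partial D_1)$ and the \emph{horizontal face} $\partial P\times D_1$, on which $\pi$ is the projection.
\end{defn}

\subsection{Open books}
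An \emph{open book} $\OB=(B,\theta)$ on a closed three-manifold $Y$ consists of an oriented link $B$ and a fibration $\theta\colon Y\setminus B\to S^1$ which equals $\arg z$ on an oriented tubular neighbourhood $B\times D_1$. The closures of the fibers are the \emph{pages}. We consider open books up to isotopy in $Y$. An open book is determined by one page, viewed as an embedded oriented surface. A fibration $\pi\colon W\to D_1$ as above induces the open book $\arg\pi$ on $\partial W$.

Let $a$ be a properly embedded arc in a page $P$. The \emph{positive stabilization} $\OB+a$ is the open book on $Y$ obtained by plumbing a positive Hopf band along $a$. Its page is $P$ with a one-handle attached along $\partial a$. Its monodromy is that of $\OB$ composed with the right-handed Dehn twist $t_c$, where $c$ is the union of $a$ and the core of the handle. Negative stabilizations use $t_c^{-1}$ instead. We write $\OB\leq\OB'$ if $\OB'$ is obtained from $\OB$ by finitely many positive stabilizations. The following properties are standard \cite{Etn,GG}.

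\begin{itemize}
\item[(S1)] Stabilization changes $\OB$ only in a small ball around $a$. The result is unchanged when $a$ is moved through properly embedded arcs in pages.
\item[(S2)] Suppose an open book has page $Q$ and monodromy $\psi_1t_c\psi_2$. Let $b\subset Q$ be a properly embedded arc which crosses $c$ once and misses the supports of $\psi_1$ and $\psi_2$. Then the open book is the positive stabilization, along $c\setminus b$, of one whose page is $Q$ cut along $b$ and whose monodromy is $\psi_1\psi_2$.
\item[(S3)] If $\OB$ is induced by an achiral Lefschetz fibration on $W$, then so is each stabilization of $\OB$. The new fibration has one more critical point, whose sign is that of the stabilization.
\end{itemize}

\begin{lem}\label{lem:commute}
Let $\OB\leq\OB'$ and let $a$ be an arc in a page of $\OB$. Then $\OB+a\leq\OB'+a'$ for some arc $a'$ in a page of $\OB'$.
\end{lem}
\begin{proof}
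By induction we may assume that $\OB'=\OB+b$. Move $b$ to a page not containing $a$, with its endpoints off those of $a$. By (S1) the two stabilizations now take place in disjoint balls, so $(\OB+a)+b=(\OB+b)+a$.
\end{proof}

\subsection{Contact structures}
Contact structures are positive and cooriented. An open book \emph{supports} $\xi$ if, after an isotopy, $\xi$ has a Reeb field which is positively tangent to the binding and positively transverse to the interiors of the pages.

\begin{thm}[Giroux \cite{Gir}; see also \cite{BHH,Etn,LV}]\label{thm:giroux}
Every open book supports a contact structure, unique up to isotopy. Two open books $\OB,\OB'$ on $Y$ support isotopic contact structures if and only if $\OB\leq\OB''$ and $\OB'\leq\OB''$ for some $\OB''$. Every Legendrian link lies on a page of some supporting open book, with page framing equal to its contact framing.
\end{thm}

\begin{thm}[Eliashberg \cite{Eli}]\label{thm:ot}
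Two overtwisted contact structures on a closed three-manifold which are homotopic as oriented plane fields are isotopic.
\end{thm}

Oriented plane fields on $S^3$ are classified by Gompf's invariant $\Theta$ \cite{Gom}. It equals $c_1^2-2\chi-3\sigma$ for any almost-complex four-manifold inducing the plane field as the complex tangencies of its boundary. It changes sign with the orientation of $S^3$.

Let $\xi_q$ be the contact structure on $S^3$ supported by the trivial open book after $q$ negative stabilizations. For $q\geq1$ it is overtwisted, and by \cite{DGS,EF} we have
\begin{equation}\label{eq:theta}
\Theta(\xi_q)=4q-2 .
\end{equation}
By (S3), this open book is induced by a fibration on $B^4$ with $q$ negative critical points.

The next two lemmas are known (see \cite{AO,EF} and \cite[Chapter 13]{CE}). We recall their proofs.

\begin{lem}\label{lem:handles}
Let $W_0$ carry an achiral Lefschetz fibration over the disk whose boundary open book supports $\xi_0$. Let $W$ be obtained by attaching Weinstein one- and two-handles along $(\partial W_0,\xi_0)$. Then $W$ carries such a fibration, with the same number of negative critical points, whose boundary open book supports the resulting contact structure.
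\end{lem}
\begin{proof}
For a one-handle, attach a band to the fiber and extend the monodromy by the identity. For a two-handle, Theorem~\ref{thm:giroux} and (S1) give a positive stabilization having the Legendrian attaching circle on a page. This stabilization extends to the fibration by (S3). The handle has framing one less than the page framing, so it adds a positive critical point. The new open book supports the result of Legendrian surgery \cite{Etn}.
\end{proof}

\begin{lem}\label{lem:flexible}
Let $(M,J)$ be an almost-complex cobordism from $Y_0$ to $Y_1$ built from one- and two-handles. Let $\xi_0$ be an overtwisted contact structure homotopic to the complex tangencies of $Y_0$. Then the handles can be attached to $(Y_0,\xi_0)$ as Weinstein handles, so that the resulting contact structure on $Y_1$ is overtwisted and homotopic to the complex tangencies of $Y_1$.
\end{lem}
\begin{proof}
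Fix a ball containing an overtwisted disk, and attach the one-handles away from it. Almost-complex structures are sections of an $S^2$-bundle, so the resulting structure is homotopic to $J$ over the one-handles.

Make the attaching link of the two-handles Legendrian, again outside the ball. Stabilizing a component lowers its contact framing by one. Taking a connected sum with the boundary of an overtwisted disk raises it by one. Each operation changes the rotation number by $\pm1$, with the sign at our disposal. Use parallel copies of the overtwisted disk, leaving one copy untouched. We can then make each contact framing one more than the given framing, and afterwards change the rotation numbers by arbitrary even integers.

The extensions of an almost-complex structure over a two-handle form a torsor over $\pi_2(S^2)=\Z$, and a change of the rotation number by two acts as a generator \cite{Gom}. We can therefore realize the homotopy class of $J$. The untouched disk survives in $Y_1$.
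\end{proof}

\section{Cables and stabilizations}\label{sec:cables}

In this section we prove Theorem~\ref{thm:D}. We describe the cable of an open book by means of a branched cover of its page over the disk, and we then use the freedom in choosing this cover.

\begin{defn}\label{defn:cable}
Let $\OB=(B,\theta)$ be an open book, with coordinates $(w,z)$ on $B\times D_1$ as above. Let $h\colon B\to S^1$ be an orientation preserving covering of degree $n\geq1$ on each component. Let $\beta$ be a cutoff function equal to $1$ on $[0,\frac12]$ and to $0$ near $1$. For small $\varepsilon>0$, the \emph{$n$-cable} of $\OB$ is the open book with binding $\{z^2=\varepsilon h(w)\}$ and fibration
\[
\theta'=\arg\big(z^2-\varepsilon\beta(|z|)h(w)\big)\ \text{ on } B\times D_1,\qquad \theta'=2\theta\ \text{ elsewhere}.
\]
\end{defn}

The map $\theta'$ is submersive in the $z$-direction where $z\neq0$, and along $B$ where $z=0$. Up to isotopy the cable does not depend on the choices. Its binding is the $(2,n)$-cable of $B$ with respect to the page framing.

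\subsection{Vanishing arcs}
A \emph{simple branched cover} $h\colon P\to D_1$ is an orientation preserving branched cover with $h^{-1}(\partial D_1)=\partial P$, whose critical points are interior double points with distinct values. Consider an embedded path from a critical value to $\partial D_1$ avoiding the other critical values. The component of its preimage through the critical point is a properly embedded arc in $P$, which we call a \emph{vanishing arc} of $h$.

\begin{lem}\label{lem:arc}
Let $P$ be a surface with boundary, let $a\subset P$ be a properly embedded arc, and let $n\geq4$. Then there is a simple branched cover $h\colon P\to D_1$ which has degree $n$ on each boundary component and has $a$ as a vanishing arc.
\end{lem}
\begin{proof}
First note that a connected surface of genus $g$ with $b\geq1$ boundary components has a simple branched cover with any prescribed positive boundary degrees of sum $N\geq2$. Indeed, write a permutation with these cycle lengths as a product of $N-b$ transpositions. Append $b-1$ pairs of equal transpositions to make the monodromy transitive, and then $g$ further such pairs.

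Let $P_1$ be $P$ cut along $a$. Assign degree $n$ to the boundary circles not meeting $a$. If $a$ joins two different circles, assign degree $2n$ to the one new circle. Otherwise assign degrees $2$ and $n-2$ to the two new circles. Every component of $P_1$ then has total degree at least two, so there is a simple branched cover $h_1\colon P_1\to D_1$ with these degrees.

Fix a short interval $I\subset\partial D_1$ and select two of its lifts. In the first case take two lifts on the new circle which are $n$ sheets apart. In the second case take one on each new circle. After an isotopy of $P_1$, the selected lifts are the two copies of $a$.

Now enlarge the disk by attaching a half-disk along $I$. Extend $h_1$ over the half-disk by a double branched cover joining the two selected sheets, and trivially on the other sheets. This attaches a band to $P_1$ and so recovers $P$, with degree $n$ on every boundary circle. The cocore of the band is isotopic to $a$. It lies over a path from the new critical value to the boundary, so it is a vanishing arc.
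\end{proof}

\subsection{The monodromy of a cable}

\begin{prop}\label{prop:cable}
Let $\OB$ be an open book with page $P$. Let $h$ be a simple branched cover of $P$ over the disk, of degree $n$ on each boundary component, and let $a$ be a vanishing arc of $h$. Then the $n$-cable $\OB'$ of $\OB$ satisfies $\OB+a\leq\OB'$.
\end{prop}
\begin{proof}
Take the target of $h$ to be $D_2$. Let $w_1,\dots,w_m$ be the critical points, and assume that their values $u_j$ lie in the interior of $D_{1/2}$. Then $P$ is the union of $P_0:=h^{-1}(D_{1/2})$ and a collar. In the first three steps we assume that $\OB$ has trivial monodromy. Thus $Y=\partial M$ with $M=P\times D_2$, and $\theta=\arg z$.

\emph{Step 1: a formula for the cable.}
For $0<\tau\leq1$ put $G_\tau(w,z)=z^2-\tau h(w)$. On $\partial M$ this function vanishes transversally along a link in $\partial P\times D_2$, and $\arg G_\tau$ is a submersion off this link. On $P\times\partial D_2$ this holds because $|\tau h|<4=|z^2|$. For small $\tau$ these properties persist while we turn on the cutoff function of Definition~\ref{defn:cable}. Hence every $\arg G_\tau$ defines the cable $\OB'$.

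The part of the page $\{\arg G_\tau=0\}$ lying over $P_0$ with $\operatorname{Re}z>0$ is a graph over $P_0$. As $\tau\to0$ it converges to the subsurface $P_0\times\{2\}$ of a page of $\OB$.

\emph{Step 2: a Lefschetz fibration inducing the cable.}
Put $G=G_1$ and $E=G^{-1}(D_1)\subset M$. Then $G\colon E\to D_1$ is a Lefschetz fibration with positive critical points $(w_j,0)$. On the set $\{|G|\geq1\}$ consider the following real vector fields, written in complex notation:
\[
v_0=\frac{G}{2z}\,\partial_z\quad\text{where } |h|<1,\qquad\quad
v_1=\frac z2\,\partial_z+h^*(u\partial_u)\quad\text{where } |h|>\tfrac12 .
\]
Here $h^*(u\partial_u)$ is the lift of the Euler vector field of $D_2$. Both fields satisfy $dG(v_i)=G$ and point outwards along $P\times\partial D_2$. The field $v_1$ also points outwards along $\partial P\times D_2$.

Combine them using a partition of unity depending on $|h|$. The flow of the resulting field multiplies $G$ by $e^t$. It therefore carries the vertical face of $E$ onto $\partial M\cap\{|G|\geq1\}$, preserving $\arg G$. So $\OB'$ is the boundary open book of $G\colon E\to D_1$, with page
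\[
Q=G^{-1}(1)=\{(w,z): z^2=h(w)+1\}.
\]
Over $P_0$ the flow does not change $w$. It carries the sheet $P_0^+:=\{(w,z)\in Q: w\in P_0,\ \operatorname{Re}z>0\}$ onto the graph of Step 1. Thus $P_0^+\subset Y$ is isotopic to a page of $\OB$, compatibly with the projection to $P$.

\emph{Step 3: the vanishing cycles.}
The projection $Q\to P$ is a double cover branched over $h^{-1}(-1)$. Let $I=[-2,-1]$. Over $P\setminus h^{-1}(I)$ the cover splits into two sheets $P^\pm$, on which $\pm\operatorname{Re}z>0$.

Choose paths $\gamma_j\subset D_1$ from $u_j$ to $-1$, disjoint except at $-1$. Let $a_j$ be the vanishing arc over $\gamma_j\cup I$. After an isotopy we may assume that $a_1=a$. As $-y$ runs along $\gamma_j$, two branch points of $G^{-1}(y)\to P$ come together along $a_j$. The corresponding vanishing cycle $c_j\subset Q$ is therefore the preimage of $a_j\cap h^{-1}(\gamma_j)$. The monodromy of $\OB'$ is the product of the twists $t_{c_j}$ in some order.

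Next choose pairwise disjoint paths $\delta_j$ from $u_j$ to $\partial D_2$ which meet $I\cup\bigcup_i\gamma_i$ only in their initial points. Let $b_j\subset P^-$ be the lift of the vanishing arc over $\delta_j$. Then $b_j$ crosses $c_j$ once, and it is disjoint from $P^+$ and from $c_i$ for $i\neq j$.

Cutting $P$ along the vanishing arcs over the $\delta_j$ leaves a union of disks, each containing exactly one component of $h^{-1}(I)$. Let $Q_0$ be $Q$ cut along all the $b_j$. It is thus obtained from the closure of $P^+$ by gluing on disks, each along a single boundary arc. Hence $Q_0$ is a regular neighbourhood of $P_0^+$. Under the resulting identification $Q_0\cong P$, the arc $c_j\cap Q_0$ is isotopic to $a_j$.

\emph{Step 4: destabilization.}
Now let $\OB$ have arbitrary monodromy $\varphi$, which we may take to be supported in $P_0$. Then $Y$ is obtained from $\partial M$ by cutting along $P_0\times\{2\}$ and regluing by $\varphi$. Since $\theta'=2\theta$ away from the binding, the cable is modified in the same way. Its page is still $Q$, and its monodromy is the product of the twists $t_{c_j}$ and of $\varphi$ acting on $P_0^+$.

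The arc $b_j$ misses the support of every factor except $t_{c_j}$. Apply (S2) successively to $b_m,\dots,b_1$. The final open book has page $Q_0$, which is isotopic in $Y$ to a page of $\OB$, so it is $\OB$. The one before it is $\OB+a_1$. We conclude that $\OB+a\leq\OB'$.
\end{proof}

\subsection{Iterated cables}

\begin{thm}\label{thm:cofinal}
Let $\OB_0$ be an open book on $Y$, and for $j\geq0$ let $\OB_{j+1}$ be the $n_j$-cable of $\OB_j$, where $n_j\geq4$. If $\OB$ supports the same contact structure as $\OB_0$, then $\OB\leq\OB_j$ for all large $j$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:arc} and Proposition~\ref{prop:cable},
\begin{equation}\label{eq:absorb}
\OB_j\leq\OB_j+a\leq\OB_{j+1}\qquad\text{for every arc $a$ in a page of }\OB_j .
\end{equation}
We claim that an open book obtained from $\OB_0$ by $j$ positive stabilizations is $\leq\OB_j$. This is clear for $j=0$. If $\OB'\leq\OB_j$, then Lemma~\ref{lem:commute} and \eqref{eq:absorb} give
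\[
\OB'+a\leq\OB_j+a'\leq\OB_{j+1},
\]
and the claim follows by induction. By Theorem~\ref{thm:giroux}, $\OB$ and $\OB_0$ have a common positive stabilization. Applying the claim to it, and using $\OB_j\leq\OB_{j+1}$, finishes the proof.
\end{proof}

\section{The standard model and completions}\label{sec:completion}

We now describe the piece used for completion. It plays the role of the standard models over the torus in \cite[Section 6]{CK18}.

Let $F$ be a closed surface of genus $g$ and let $L\to F$ be a Hermitian line bundle of degree $d>0$. Let $V$ be its unit disk bundle. Put $Y=-\partial V$, so that $Y$ is oriented as the boundary of the complement of $V$ in a closed four-manifold. Denote by $z$ the tautological section of the pullback of $L$ to its total space.

\begin{defn}
Let $k\geq1$. A smooth section $s$ of $L^k$ is \emph{positive} if all its zeros are transverse and positively oriented. The associated \emph{standard model} is the map $f_s=s/z^k$, and $\OB(s)$ is the open book $\arg f_s$ on $Y$.
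\end{defn}

Positive sections exist for every $k$, and they have $kd$ zeros. Near a zero choose a unit frame $e$ of $L$, and write $s=we^k$ and $z=\zeta e$. Then $w$ is an oriented coordinate on $F$. On $Y$ we put $\zeta=\exp(-it)$. The coordinates $(t,w)$ are positively oriented on $Y$, and
\begin{equation}\label{eq:local}
f_s=w\exp(ikt).
\end{equation}
So $\OB(s)$ is indeed an open book. Its binding consists of the circle fibers over the zeros of $s$, oriented by $\partial_t$.

\begin{prop}\label{prop:model}
Let $s$ be a positive section of $L^k$.
\begin{enumerate}
\item[i)] Let $\xi$ be the horizontal distribution on $Y$ of a unitary connection whose Chern form is a positive area form. Then $\xi$ is a contact structure supported by $\OB(s)$.
\item[ii)] The $2k$-cable of $\OB(s)$ is $\OB(s')$ for a positive section $s'$ of $L^{2k}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\alpha$ be the connection form with $\alpha(\partial_t)=1$. Then $d\alpha$ is $2\pi$ times the pullback of the Chern form. So $\alpha$ is a positive contact form with Reeb field $\partial_t$. Off the binding we have $\partial_t\arg f_s=k>0$, which proves i).

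For ii), take $s'=s^2-\varepsilon\beta(|w|)e^{2k}$, where $\beta$ is a cutoff function supported near the zeros of $s$. Its zeros $w=\pm\sqrt\varepsilon$ are positive. By \eqref{eq:local} we have
\[
f_{s'}=f_s^2-\varepsilon\beta(|f_s|)\exp(2ikt),
\]
and $\exp(2ikt)$ has degree $2k$ on each binding component. This is the formula of Definition~\ref{defn:cable}.
\end{proof}

\begin{prop}\label{prop:completion}
Let $X=W\cup_YV$, and let $s$ be a positive section of $L^k$, where $k\geq2$ and $kd\geq2g$. Suppose that $W$ has an achiral Lefschetz fibration $\pi$ over the disk inducing $\OB(s)$, with $q$ negative critical points. Then $X$ has an achiral Lefschetz pencil with $q$ negative critical points, whose fiber represents $k[F]$.
\end{prop}
\begin{proof}
Choose a complex structure on $F$ for which the coordinates $w$ are holomorphic. There is a holomorphic structure on $L^k$ for which $s$ and the local frames $e^k$ are holomorphic. It is induced by a holomorphic structure on $L$, because every $\bar\partial$-operator over a Riemann surface is integrable. Rescale $s$ so that $|s|<1$. For small $\rho>0$ put
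\[
C=\{|z|^k\leq\max(|s|,\rho^k)\}\subset V .
\]

The boundary of $C$ has two faces. On $\{|z|^k=|s|\geq\rho^k\}$ the map $f_s$ is a fibration over $\partial D_1$. On $\{|z|=\rho,\ |s|\leq\rho^k\}$ it is a trivial bundle over $D_1$, whose fiber is a union of circles. Radial projection identifies $\partial C$ with $Y$ and preserves $\arg f_s$. Hence $X\cong W\cup C$.

Since $\pi$ induces $\OB(s)$, the gluing map can be isotoped so that it matches the faces and takes $\pi$ to $f_s$. Both maps are submersions near the boundary, so they agree in suitable collars. They therefore glue to a smooth map to $\C P^1$, defined away from the zeros of $s$ in $F$. It remains to perturb this map near $F$.

As $kd\geq2g$, the bundle $L^k$ is base point free. Choose a holomorphic section $s_1$ of $L^k$ having no zero in common with $s$. Let $\beta$ equal $1$ on $[0,\rho/3]$ and $0$ on $[2\rho/3,1]$. On $C$ replace $f_s$ by
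\[
f=\frac{s}{z^k-\varepsilon\beta(|z|)s_1}.
\]
The map $f_s$ is a submersion on the compact set $\{\rho/3\leq|z|\leq2\rho/3\}$, hence so is $f$ for small $\varepsilon>0$. Where $|z|\geq2\rho/3$ nothing has changed.

On $\{|z|\leq\rho/3\}$ the map $f$ is meromorphic. Its base points are given by $s=0$ and $z^k=\varepsilon s_1$. At each of them $s$ and $z^k-\varepsilon s_1$ are holomorphic coordinates, so the base points are standard and positively oriented. There are no critical points on $\{s=0\}$.

Where $s\neq0$, trivialize $L$ locally by a $k$th root of $s$, with fiber coordinate $\zeta$. Then $1/f=\zeta^k-\varepsilon s_1/s$. The critical points are given by $\zeta=0$ and $d(s_1/s)=0$, so there are finitely many. Near each of them add a small generic complex linear function, multiplied by a cutoff function. This replaces it by finitely many nondegenerate holomorphic critical points, which are positive. A further small perturbation makes all critical values distinct.

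A regular fiber over $D_1$ is a fiber of $\pi$ capped off with disks, so the fibers are connected. Before the last perturbations the fiber over $\infty$ is $\{z^k=\varepsilon s_1\}$, which represents $k[F]$.
\end{proof}

\section{Constructing achiral Lefschetz fibrations over the disk}\label{sec:disk}

In this section we produce fibrations to which Proposition~\ref{prop:completion} will be applied. We first choose the surface. As in \cite{GK04}, adding tubes simplifies its complement. A \emph{two-handlebody} is a four-manifold with only handles of index at most two.

\begin{lem}\label{lem:surface}
Let $X$ be a closed four-manifold and let $A\in H_2(X;\Z)$. There is an integer $g_0$ such that for each $g\geq g_0$ there exist a connected surface $F$ of genus $g$ representing $A$, and an embedded disk $\Delta$ meeting $F$ normally along $\gamma=\partial\Delta$ and nowhere else, such that:
\begin{enumerate}
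\item[i)] $\gamma$ does not separate $F$;
\item[ii)] the normal field of $\gamma$ in $F$ extends to a nowhere vanishing normal field of $\Delta$;
\item[iii)] the complement of a regular neighbourhood of $F\cup\Delta$ is a two-handlebody.
\end{enumerate}
\end{lem}
\begin{proof}
Represent $A$ by a connected surface $F_0$. Build $X$ from a tubular neighbourhood of $F_0$ by attaching handles of positive index. By adding cancelling pairs, we can take the number $r$ of one-handles to be any sufficiently large integer. Let $N$ be the union of the tubular neighbourhood and the one-handles. Turning the other handles upside down shows that the complement of $N$ is a two-handlebody.

Extend the cores of the one-handles to arcs ending on $F_0$. Thicken the arcs to solid tubes $D^2\times[0,1]$, attached to $F_0$ compatibly with its orientation. Let $F$ be the result of surgery on $F_0$ along these tubes, and let $\Delta_i$ be the disk $D^2\times\{\frac12\}$ in the $i$th tube. The surface $F$ represents $A$ and has genus $g(F_0)+r$. Each $\Delta_i$ satisfies i) and ii).

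The union of $F_0$ and the solid tubes collapses onto the union of $F_0$ and the arcs. It also collapses onto $F\cup\Delta_1\cup\dots\cup\Delta_r$. So $N$ is isotopic to a regular neighbourhood of the latter. Put $\Delta=\Delta_1$. The complement of a regular neighbourhood of $F\cup\Delta$ is obtained from that of $N$ by attaching two-handles with cocores $\Delta_2,\dots,\Delta_r$. This proves iii).
\end{proof}

Assume now that $d=A^2>0$. Identify a tubular neighbourhood of $F$ with the disk bundle $V$ of Section~\ref{sec:completion}, and write $X=W\cup_YV$.

\begin{prop}\label{prop:complement}
Let $F$ be as in Lemma~\ref{lem:surface}. Let $\kappa\in H^2(X;\Z)$ be an integral lift of $w_2(X)$ such that
\[
\langle\kappa,A\rangle=2-2g+d\qquad\text{and}\qquad q:=\tfrac14\big(2\chi(X)+3\sigma(X)-\kappa^2\big)\geq1 .
\]
Then $W$ has an achiral Lefschetz fibration over the disk with exactly $q$ negative critical points, whose boundary open book supports the contact structure $\xi$ of Proposition~\ref{prop:model}.
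\end{prop}
\begin{proof}
\emph{Step 1: splitting off a Weinstein handle.}
We may assume that $\Delta\cap V$ is the annulus swept out by a unit section of $L|_\gamma$. Let $\ell=\Delta\cap Y$ be the image of this section. Since $\gamma$ is nonseparating, every one-form on $\gamma$ extends to a closed form on $F$. So we can change the connection, without changing its curvature, to make the section parallel. Then $\ell$ is Legendrian for $\xi$. Its contact framing is the horizontal lift of the normal field of $\gamma$. By Lemma~\ref{lem:surface} ii), this is the framing which extends over $\Delta\cap W$.

Let $\ell'$ be a Legendrian stabilization of $\ell$, and let $(Y',\xi')$ be the result of contact $(+1)$-surgery on $\ell'$. The contact framing of $\ell'$ is one less than that of $\ell$, so the surgery framing is the framing given by $\Delta$. Hence $W=W'\cup_{Y'}U$, where $U$ is the union of a collar of $Y$ and a neighbourhood of $\Delta\cap W$. By Lemma~\ref{lem:surface} iii), $W'$ is a two-handlebody. By the cancellation lemma of Ding and Geiges \cite{DG}, $U$ is a Weinstein cobordism from $(Y',\xi')$ to $(Y,\xi)$ with a single two-handle.

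The structure $\xi'$ is overtwisted. Indeed, take a standard neighbourhood of $\ell$ containing $\ell'$, and a Legendrian divide on its boundary torus. This curve has the slope of the surgery, so it bounds a disk in $Y'$. Its contact framing and its disk framing both equal the framing given by the torus. It is thus a Legendrian unknot with Thurston--Bennequin number zero.

\emph{Step 2: an almost-complex structure.}
The connection splits $TV$ as a sum of two complex line bundles. This gives an almost-complex structure on $V$ with complex tangencies $\xi$ along $Y$. It glues with a structure compatible with the Weinstein cobordism $U$. We obtain a structure $J_0$ on $V\cup U$, with complex tangencies $\xi'$ along $Y'$ and with
\[
\langle c_1(J_0),[F]\rangle=2-2g+d.
\]

Let $B^4\subset W'$ be the zero-handle, which we may assume to be unique. The complement $X\setminus\operatorname{int}B^4$ has the homotopy type of a three-complex. It therefore carries an almost-complex structure $J$ with $c_1(J)=\kappa$.

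The manifold $V\cup U$ has the homotopy type of the two-complex $F\cup\Delta$. Since $\gamma$ is nonseparating, restriction gives $H^2(V\cup U;\Z)\cong H^2(F;\Z)=\Z$. Consequently an almost-complex structure on $V\cup U$ is determined up to homotopy by the value of $c_1$ on $F$. After a homotopy, $J$ agrees with $J_0$ on $V\cup U$.

Let $\xi_J$ be the field of complex tangencies on $S^3=\partial B^4$. The boundary of $X\setminus\operatorname{int}B^4$ is $-S^3$, so
\[
\Theta(\xi_J)=-\big(\kappa^2-2(\chi(X)-1)-3\sigma(X)\big)=4q-2 .
\]
By \eqref{eq:theta}, $\xi_J$ is homotopic to $\xi_q$. The latter is overtwisted because $q\geq1$.

\emph{Step 3: the fibration.}
Apply Lemma~\ref{lem:flexible} to $W'\setminus\operatorname{int}B^4$. This exhibits it as a Weinstein cobordism from $(S^3,\xi_q)$ to an overtwisted structure on $Y'$ which is homotopic to $\xi'$. By Theorem~\ref{thm:ot} this structure is isotopic to $\xi'$, so we can attach $U$.

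Thus $W$ is obtained from $B^4$ by attaching Weinstein handles along $(S^3,\xi_q)$, and the resulting contact structure on $Y$ is isotopic to $\xi$. Now apply Lemma~\ref{lem:handles} to the fibration on $B^4$ with $q$ negative critical points.
\end{proof}

\section{Constructing achiral Lefschetz pencils}\label{sec:pencils}

We can now assemble the pencils. The general statement is the following.

\begin{thm}\label{thm:precise}
Let $X$ be a closed four-manifold and let $A\in H_2(X;\Z)$ satisfy $A^2>0$. There is a constant $N_A$ with the following property. Let $\kappa$ be an integral lift of $w_2(X)$ such that
\[
-\langle\kappa,A\rangle\geq N_A\qquad\text{and}\qquad q:=\tfrac14\big(2\chi(X)+3\sigma(X)-\kappa^2\big)\geq1 .
\]
Then for all large $j$, the manifold $X$ admits an achiral Lefschetz pencil with exactly $q$ negative critical points whose fiber represents $2^jA$.
\end{thm}
\begin{proof}
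Put $N_A=2g_0-2-A^2$, with $g_0$ as in Lemma~\ref{lem:surface}. Since $\kappa$ is characteristic, the equation $2g-2=A^2-\langle\kappa,A\rangle$ defines an integer $g$, and $g\geq g_0$. Let $F$ be the surface of genus $g$ given by Lemma~\ref{lem:surface}, and write $X=W\cup_YV$. By Proposition~\ref{prop:complement}, $W$ has a fibration with $q$ negative critical points whose boundary open book $\OB$ supports $\xi$.

Choose a positive section $s_1$ of $L^2$. By Proposition~\ref{prop:model} ii), there are positive sections $s_j$ of $L^{2^j}$ such that $\OB(s_{j+1})$ is the $2^{j+1}$-cable of $\OB(s_j)$ for all $j\geq1$. By Proposition~\ref{prop:model} i), $\OB(s_1)$ supports $\xi$. Theorem~\ref{thm:cofinal} then gives $\OB\leq\OB(s_j)$ for all large $j$.

By (S3) we can stabilize the fibration on $W$ until it induces $\OB(s_j)$, adding only positive critical points. For large $j$ we also have $2^jA^2\geq2g$, so Proposition~\ref{prop:completion} completes the fibration to the required pencil.
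\end{proof}

What remains is to find suitable classes $A$ and $\kappa$. This is where indefiniteness is used. We identify homology and cohomology by Poincar\'e duality.

\begin{thm}\label{thm:indefinite}
Every closed four-manifold with indefinite intersection form admits an achiral Lefschetz pencil.
\end{thm}
\begin{proof}
Choose integral classes $A$ and $v$ with $A^2>0$, $v^2<0$ and $v\cdot A>0$. Let $\kappa_0$ be an integral lift of $w_2$, and put $\kappa=\kappa_0-2mv$. As $m\to\infty$, both $\langle\kappa,A\rangle$ and $\kappa^2$ tend to $-\infty$. So Theorem~\ref{thm:precise} applies for large $m$.
\end{proof}

\begin{thm}\label{thm:count}
Let $X$ be a closed indefinite four-manifold with $b_2\geq3$, and let $q\geq1$. Then $X$ admits an achiral Lefschetz pencil with exactly $q$ negative critical points if and only if $q\equiv1-b_1+b^+\pmod2$.
\end{thm}
\begin{proof}
We have $\chi+\sigma=2(1-b_1+b^+)$. The parity condition is therefore equivalent to
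\begin{equation}\label{eq:parity}
2\chi+3\sigma-4q\equiv\sigma\pmod 8 .
\end{equation}
The square of a characteristic element is congruent to $\sigma$ modulo $8$, so the condition is necessary by \eqref{eq:q}.

Conversely, assume \eqref{eq:parity}. By the classification of indefinite unimodular forms, the intersection lattice splits as $H\oplus H'$. Here $H'\neq0$, and $H$ has a basis $e_1,e_2$ with $e_1^2=e_2^2=0$ and $e_1\cdot e_2=1$. Put $A=e_1+e_2$.

Let $\kappa'\in H'$ be characteristic and let $m\in\Z$. The element $2me_1+2e_2+\kappa'$ is the image of an integral lift $\kappa$ of $w_2$, and
\[
\kappa^2=8m+\kappa'^2,\qquad\langle\kappa,A\rangle=2m+2 .
\]
Since $\kappa'^2\equiv\sigma\pmod8$, for each $\kappa'$ there is an $m$ with $\kappa^2=2\chi+3\sigma-4q$. As $H'\neq0$, we can make $|\kappa'^2|$, and hence $|m|$, arbitrarily large. After replacing $\kappa$ by $-\kappa$ if necessary, we have $-\langle\kappa,A\rangle\geq N_A$. Now apply Theorem~\ref{thm:precise}.
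\end{proof}

Pencils without negative critical points exist exactly on symplectic manifolds \cite{Don,GS}, so we obtain the following.

\begin{cor}\label{cor:minimal}
Let $X$ be a closed indefinite four-manifold with $b_2\geq3$. The least number of negative critical points of an achiral Lefschetz pencil on $X$ is zero if $X$ has a symplectic form inducing its orientation. Otherwise it is one if $b^+-b_1$ is even, and two if $b^+-b_1$ is odd.
\end{cor}

\section{Examples and applications}\label{sec:applications}

We first turn to log-symplectic geometry. A \emph{log-symplectic structure} on a four-manifold $X$ is a Poisson structure $\Pi$ for which $\Pi\wedge\Pi$ vanishes transversally, along its \emph{singular locus} $Z$. Equivalently \cite{GMP}, it is a symplectic form on the Lie algebroid $TX(-\log Z)$ of vector fields tangent to $Z$.

A \emph{Lie algebroid Lefschetz fibration} is a Lie algebroid morphism which is a Lefschetz fibration over the loci where the anchors are invertible, and is fiberwise surjective elsewhere. We use the following Gompf--Thurston theorem.

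\begin{thm}[{\cite[Section 4]{CK18}}]\label{thm:GT}
Let $(\varphi,f)\colon\mathcal A_X\to\mathcal A_\Sigma$ be a Lie algebroid Lefschetz fibration with connected fibers, between Lie algebroids of ranks four and two over compact connected manifolds. Suppose that $\mathcal A_\Sigma$ has a symplectic form. Suppose also that some closed $\mathcal A_X$-two-form pairs nontrivially with the fibers where the anchor is invertible, and is nondegenerate on $\ker\varphi$ where it is not. Then $\mathcal A_X$ has a symplectic form.
\end{thm}

\begin{thm}\label{thm:log}
For a closed four-manifold $X$ the following are equivalent:
\begin{enumerate}
\item[i)] $b^+(X)>0$;
\item[ii)] some blow-up of $X$ admits an achiral Lefschetz fibration over $S^2$ with connected fibers and a section;
\item[iii)] some blow-up of $X$ admits a log-symplectic structure with nonempty singular locus.
\end{enumerate}
In this case the singular locus can be taken to be a connected surface bundle over the circle whose monodromy is a product of one or two Dehn twists.
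\end{thm}
\begin{proof}
Assume i). Then $X\#2\CPb$ is indefinite and has $b_2\geq3$. By Theorem~\ref{thm:count} it has a pencil with one or two negative critical points. Blowing up the base locus gives ii).

The implication from ii) to iii) is known \cite{Cav,CK19}. We recall the argument in order to identify the singular locus. Let $f\colon\widetilde X\to S^2$ be the fibration. Choose a disk $D\subset S^2$ with the negative critical values in its interior and the positive ones outside it. Put $Z=f^{-1}(\partial D)$. Since $f$ is a submersion near $Z$, it induces a morphism
\[
\varphi\colon T\widetilde X(-\log Z)\to TS^2(-\log\partial D).
\]
Near $Z$ this morphism is surjective, and the anchor identifies $\ker\varphi$ with $\ker df$.

Both Lie algebroids have orientations which agree with the given ones outside $f^{-1}(D)$ and $D$, and are opposite to them inside. For these orientations all critical points are positive. So $\varphi$ is a Lie algebroid Lefschetz fibration. Its target is oriented and has rank two, hence is symplectic.

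Take a closed two-form Poincar\'e dual to the section. By Thurston's patching argument we can add an exact form to make it an area form on the fibers over $\partial D$. Its pullback under the anchor satisfies the hypotheses of Theorem~\ref{thm:GT}, which gives iii). The monodromy of $Z\to\partial D$ is the product of the twists given by the negative critical points, and this proves the last assertion.

Finally, assume iii). By \cite{Cav}, a closed oriented log-symplectic four-manifold with nonempty singular locus has a nonzero real cohomology class of degree two and square zero. The blow-up is therefore not negative definite, and i) follows.
\end{proof}

We end with some examples.

\begin{exa}
The manifolds $K3\#K3$ and $K3\#K3\#K3$ are not symplectic, as their Seiberg--Witten invariants vanish. They have $b^+=6$ and $b^+=9$. By Corollary~\ref{cor:minimal}, the first has a pencil with exactly one negative critical point. The second has a pencil with exactly two, and none with fewer.
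\end{exa}

\begin{exa}
A closed hyperbolic four-manifold has signature zero. If it has $b_2>0$ it is indefinite, so it admits an achiral Lefschetz pencil and has a log-symplectic blow-up.
\end{exa}

\begin{exa}\label{exa:definite}
Let $X=\C P^2\#m(S^1\times S^3)$. Here $\kappa^2\geq1$ for every characteristic class $\kappa$, so \eqref{eq:q} gives $q\leq2-m$. Hence $X$ has no achiral Lefschetz pencil when $m\geq3$. This is the obstruction of \cite[Section 8.4]{GS}. By Theorem~\ref{thm:indefinite}, it disappears after a single blow-up.
\end{exa}

\begin{rem}
The monodromy of a pencil is a factorization of the boundary multitwist of a compact surface into Dehn twists and their inverses. By Theorem~\ref{thm:count}, every closed indefinite four-manifold with $b_2\geq3$ arises from such a factorization containing at most two inverses.
\end{rem}

\begin{rem}
Our method needs fibers of positive square, because cabling uses the zeros of a section of the normal bundle of $F$. It does not decide whether every indefinite four-manifold is itself log-symplectic. For stable generalized complex structures, the evident necessary condition of being almost-complex was recently shown not to be sufficient \cite{CW}.
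\end{rem}

\end{document}
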